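\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}
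\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Asymptotic Fermat over cyclic and other totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\ge5$ be a prime. We prove the asymptotic Fermat's Last Theorem over all but finitely many cyclic number fields of degree $\ell$. We also prove it over every totally real field that has a prime of residue degree one above $2$ and satisfies a mild condition at $3$. For example, it holds over $\Q(\sqrt{17})$, and over $100\%$ of totally real cubic fields. The main tool is a Frey motive of rank three coming from a family with good reduction at $2$.
\end{abstract}

\keywords{Fermat equation, unit equation, cyclic fields, automorphy lifting}
\subjclass[2020]{Primary 11D41; Secondary 11F80, 11R20}
\maketitle

\section{Introduction}

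Let $K$ be a totally real number field. We say that \textbf{asymptotic Fermat} holds over $K$ if the equation
\begin{equation}\label{eqn:fermat}
a^p+b^p+c^p=0,\qquad a,b,c\in K^\times,
\end{equation}
has no solutions for all sufficiently large primes $p$. This is expected for every such $K$. Freitas and Siksek \cite{FS} related the problem to the equation
\begin{equation}\label{eqn:sunit}
\lambda+\mu=1,\qquad \lambda,\mu\in\OO_K[1/2]^\times.
\end{equation}
For example, if $K$ has a prime $\fP\mid2$ of residue degree one, they prove asymptotic Fermat provided that every solution to \eqref{eqn:sunit} satisfies $|\ord_\fP\lambda|,|\ord_\fP\mu|\le4\ord_\fP2$. Criteria of this kind have since been verified for many families, as in \cite{FKS1,FKS2}. Very recently Freitas and Kraus \cite{FK} reached a set of real quadratic fields of density one. Solutions to \eqref{eqn:sunit} with large valuations have remained an obstruction. Over $\Q(\sqrt{17})$, for instance, they occur, and \eqref{eqn:fermat} has been settled for a set of exponents of density $3/4$ \cite{CES}.

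Freitas, Kraus and Siksek \cite{FKS} showed that for a prime $\ell\ge5$ the equation $\lambda+\mu=1$ is soluble in \emph{units} over only finitely many cyclic fields of degree $\ell$. Their argument uses that $\lambda$ and $\mu$ have norm $\pm1$. It does not control \eqref{eqn:sunit}, and so it does not by itself apply to the Fermat equation. In this paper we remove the obstruction coming from large valuations.

\begin{theorem}\label{thm:cyclic}
Let $\ell\ge5$ be a prime. Asymptotic Fermat holds over all but finitely many cyclic number fields of degree $\ell$.
\end{theorem}

Our other results concern fields satisfying the following condition.
\begin{enumerate}
\item[(T)] Some prime of $K$ above $3$ has ramification index divisible by neither $4$ nor $9$.
\end{enumerate}
This holds if $3$ is unramified in $K$. It also holds for every field of degree $2,3,5,6,7,10$ or $11$.

\begin{theorem}\label{thm:degreeone}
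Let $K$ be a totally real field satisfying \textup{(T)}. If $K$ has a prime of residue degree one above $2$, then asymptotic Fermat holds over $K$.
\end{theorem}

There is no hypothesis here on unit equations or class groups. Both theorems follow from a more precise statement.

\begin{theorem}\label{thm:main}
Let $K$ be a totally real field satisfying \textup{(T)}. There is a constant $B_K$ such that the following hold whenever $(a,b,c)$ solves \eqref{eqn:fermat} with $p>B_K$.
\begin{enumerate}[(i)]
\item $\ord_\fP a=\ord_\fP b=\ord_\fP c$ for every prime $\fP\mid2$.
\item If $[K:\Q]$ is odd and $2$ is inert in $K$, then there is a solution to
\begin{equation}\label{eqn:unit}
\lambda+2^n\mu=1,\qquad\lambda,\mu\in\OO_K^\times,\quad n\in\{0,2,3\}.
\end{equation}
\end{enumerate}
\end{theorem}

We give two applications in small degree.

\begin{corollary}\label{cor:quad}
Asymptotic Fermat holds over $\Q(\sqrt d)$ for every squarefree $d>1$ with $d\not\equiv5\pmod8$.
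\end{corollary}

Together with \cite[Theorem 1.2]{FK}, this covers every $d\ne5$ prime to $3$.

\begin{corollary}\label{cor:cubic}
Asymptotic Fermat holds over $100\%$ of totally real cubic fields, ordered by discriminant.
\end{corollary}

Here is the idea of the proof. The factor $2^8$ in the $j$-invariant of the Frey curve prevents one from removing $2$ from the level. We therefore also use the motive attached to ${}_3F_2(\frac13,\frac13,\frac13;1,1;t)$ at $t=-a^p/c^p$. This family has good reduction at $2$, so its mod $p$ representation is unramified there. If (i) fails, two eigenvalues of a Frobenius element above $2$ have ratio equal to the norm of the prime. This is impossible for a cusp form of bounded level once $p$ is large.

Two things must be proved. The mod $p$ representation must be irreducible, which we deduce from the Frey curve and a calculation at $3$. The motive must also be automorphic over a field independent of the solution. For this we prove a lifting theorem (Theorem~\ref{thm:lift}) that allows any prime, any ramification away from that prime, and any component of the semistable deformation ring at it.

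Hypergeometric Frey objects of rank two, and congruences between them, are due to Darmon \cite{Darmon} and were developed in \cite{GP}. Our change of parameter is modelled on Wiles's $3$--$5$ switch. The lifting theorem uses Taylor's Ihara avoidance \cite{Taylor}, with cycles as in Shotton \cite{Shotton}, and treats the prime $2$ in the spirit of Thorne \cite{Thorne}. Its new step is a parity argument for level raising. This builds on Ribet's use of adjoint maps \cite{Ribet} and Manning's use of self-dual patched modules \cite{Manning}.

\bigskip
\noindent\textbf{Remark.} Condition (T) is used only to prove irreducibility. We do not compute $B_K$, and we do not settle $\Q(\sqrt5)$. One input, in Lemma~\ref{lem:lower}, is a theorem from the recent preprint of Bartlett, Le Hung and Levin \cite{BLL}.

\section{An Automorphy Lifting Theorem}\label{sec:lift}

In this section and the next, $p$ is any prime. Let $F$ be a CM field with maximal totally real subfield $F^+$ and complex conjugation $\cc$. Write $\epsilon$ for the cyclotomic character. A continuous, almost everywhere unramified $\rho:G_F\to\GL_3(\Qbar_p)$ is \textbf{polarized} if $\rho^\cc\cong\rho^\vee$. It is \textbf{automorphic} if $\rho\otimes\epsilon^{-1}$ is attached to a conjugate self-dual cuspidal representation of $\GL_3(\mathbb A_F)$ of weight $0$. It is \textbf{Steinberg} at a place if its monodromy operator there has rank $2$.

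We use freely temperedness and local-global compatibility at all finite places \cite{Car}. We also use solvable base change and descent for representations that stay irreducible \cite[\S2.2]{BLGGT}, and the existence of solvable extensions with prescribed completions \cite[Lemma 4.1.2]{CHT}.

Let $W$ be the quotient of $\mathfrak{gl}_3(\Fbar_p)$ by the scalars; it is dual to $\mathfrak{sl}_3$. We call a finite irreducible subgroup $H\subset\SL_3(\Fbar_p)$ \textbf{large} if $H^0(H,W)=H^1(H,W)=0$, and every non-zero submodule of $W$ has a non-zero vector fixed by some element of $H$ with three distinct eigenvalues.

Let $\OO$ be the ring of integers of a sufficiently large $p$-adic field, with uniformizer $\varpi$. For $L/\Q_p$ finite, let $R_L^{\rm st}$ be the reduced $\OO$-flat ring of lifts of the trivial representation of $G_L$ that have determinant $1$ and are semistable with Hodge--Tate weights $-1,0,1$. It is equidimensional of relative dimension $8+3[L:\Q_p]$. It is regular at a point with tempered Weil--Deligne representation, and the rank of monodromy at such a point depends only on its component \cite{Kisin,BG}. Two representations of a $p$-adic Galois group are \textbf{linked} if, over some finite extension $L$, they give points on a common irreducible component of $\Spec R_L^{\rm st}$. One may always enlarge $L$.

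\begin{theorem}\label{thm:lift}
Let $\rho,\rho':G_F\to\SL_3(\Qbar_p)$ be polarized. Suppose that $\rhobar\cong\rhobar'$, that $\rhobar(G_{F(\zeta_{p^\infty})})$ is large, and that $\rho$ and $\rho'$ are linked at every place above $p$. If $\rho'$ is automorphic, then so is $\rho$.
\end{theorem}

We need one more kind of local ring. Let $v\nmid p$ have norm $q\equiv1\pmod{p^2}$. A lift of the trivial representation at $v$ is a pair of matrices with $\Phi\Sigma\Phi^{-1}=\Sigma^q$. Let $R_v^1$ be the reduced flat ring of lifts of determinant $1$ with $\Sigma$ unipotent. Define $R_v^\chi$ in the same way, with $\Sigma$ having eigenvalues $1,\zeta_{p^2},\zeta_{p^2}^{-1}$.

\begin{lemma}\label{lem:conj}
For each of the rings $R_L^{\rm st}$, $R_v^1$, $R_v^\chi$, two $\Qbar_p$-points that are conjugate under $\GL_3(\Qbar_p)$ lie on the same components.
\end{lemma}
\begin{proof}
Let $\sigma$ be a point on a component $\mathfrak Y$ of the rigid generic fibre. The elements $g$ for which $g\sigma g^{-1}$ has trivial reduction form an open subspace $\mathfrak G\subset\GL_3$. It is stable under left multiplication by the connected group $\GL_3(\overline\Z_p)$. For $k$ in this group and $d$ diagonal, the condition $dk\in\mathfrak G$ is convex in the valuations of $d$. By the Cartan decomposition $\mathfrak G$ is connected, hence irreducible. The connected group of matrices congruent to $1$ preserves $\mathfrak Y$. So $g\sigma g^{-1}\in\mathfrak Y$ on an open part of $\mathfrak G$, and hence on all of it.
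\end{proof}

\begin{lemma}\label{lem:link}
Two Steinberg representations of a $p$-adic Galois group, with determinant $1$ and Hodge--Tate weights $-1,0,1$, are linked.
\end{lemma}
\begin{proof}
Over a suitable $L\ni\zeta_p$, weak admissibility shows that both are upper triangular with diagonal $(\epsilon,1,\epsilon^{-1})$. All such representations are semistable, and they form an affine space because $H^2(G_L,\Q_p(2))=0$. Join the two points by a closed disc, and conjugate by a diagonal matrix so that the whole family has trivial reduction. The family lies in one component. Now apply Lemma~\ref{lem:conj}.
\end{proof}

For a partition $\nu$ of $3$, put $m(\nu)=3!/\prod\nu_i!$. Let $X_\nu$ be the union of the components of $\Spec R_v^1$ on which $\Sigma$ has generic Jordan type $\nu$. A bar denotes the cycle of the special fibre.

\begin{lemma}\label{lem:local}
The rings $R_v^1$ and $R_v^\chi$ have relative dimension $8$. Moreover:
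\begin{enumerate}[(i)]
\item $\Spec R_v^\chi$, $X_{111}$ and $X_{21}$ are irreducible.
\item $\overline{\Spec R_v^\chi}=\sum_\nu m(\nu)\overline{X_\nu}$, and distinct $\overline{X_\nu}$ have no common component.
\item Let $(D,D')$ be $(X_{111},X_{21})$, or let $D=X_{21}$ and let $D'$ be a component of $X_3$. There is a point of characteristic zero that lies only on $D$ and $D'$, where $D$ is smooth and $\Phi$ has distinct eigenvalues. Near it, $D\cap D'$ is a reduced divisor $z=q$ in $D$, where $z$ is a ratio of two eigenvalues of $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to conjugacy, the general points of each scheme in (i) lie in one irreducible family. For $R_v^\chi$ and $X_{111}$ we take $\Phi$ and $\Sigma$ diagonal. For $X_{21}$ we take $\Sigma$ a fixed transvection and $\Phi$ diagonal with entries $\alpha,q\alpha,(q\alpha^2)^{-1}$. So (i) follows from Lemma~\ref{lem:conj}.

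For (ii), first consider the corresponding schemes of finite type in $\GL_3^2$, with no condition on $\det\Phi$. In the special fibre $\Sigma^q=\Sigma$. It consists of commuting pairs with $\Sigma$ unipotent, and has one $9$-dimensional component $Z_\nu$ for each Jordan type $\nu$. At the generic point of $Z_\nu$, the generalized eigenspaces of $\Phi$ have dimensions $\nu_i$, and $\Sigma$ is regular on each.

In the $\chi$ case, $\Phi$ and $\Sigma$ commute over $\OO$. Near this generic point the scheme is, \'etale locally, smooth over the scheme of factorizations of the characteristic polynomial of $\Sigma$ into monic factors of degrees $\nu_i$. The latter is finite flat of degree $m(\nu)$ over $\OO$, with a single closed point. So $Z_\nu$ has multiplicity $m(\nu)$.

In the unipotent case, the locus where $\Sigma$ has type $\nu$ is smooth over $\OO$, being a torsor under the centralizer over a conjugacy class. Its closure contains $Z_\nu$ with multiplicity one. It contains no $Z_{\nu'}$ with $\nu'$ smaller, because on its special fibre $\Phi$ has at most as many distinct eigenvalues as $\nu$ has parts.

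The resulting identity survives pullback along the finite flat map $(\Phi,\Sigma,y)\mapsto(y\Phi,\Sigma)$ from $\{\det\Phi=1\}\times\mathbb G_m$, and then completion. This proves (ii) and the dimension statement.

For (iii), take $\Phi$ with eigenvalues $\alpha,q\alpha,\alpha'$. In the first case take $\alpha'$ general and $\Sigma=1$. In the second take $\alpha'=q^2\alpha$, with $\log\Sigma$ of rank one mapping the $\alpha$-line to the $q\alpha$-line. Then $q\alpha$ is a cube root of unity, and by Lemma~\ref{lem:conj} its values account for all the components of $X_3$. In both cases the local equation is $(z-q)y=0$, where $y$ is the new entry of $\log\Sigma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lift}}\label{sec:patch}

Choose $k$ so that elements of $p$-power order in $\PGL_3(F)$ have order at most $p^k$. We can choose it in terms of $F\cap\Q(\zeta_{p^\infty})$ alone. After a solvable base change linearly disjoint from $F(\rhobar,\zeta_{p^\infty})$, we may assume the following.
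\begin{itemize}
\item $F/F^+$ is unramified at all finite places.
\item $\rho$ and $\rho'$ are unramified outside a finite set $S=S_p\sqcup S'$ of split places of $F^+$, where $S_p$ is the set of places above $p$. At each place of $S$, $\rhobar$ is trivial.
\item At $v\in S_p$, both representations lie on one component of $R_{F_v^+}^{\rm st}$.
\item At $v\in S'$, both are unipotently ramified, and $q_v\equiv1\pmod{p^{k+2}}$.
\end{itemize}
We enlarge $\OO$ so that all components of the local rings, and of their special fibres, are geometrically integral.

\subsection*{Deformations}
Let $\cG=\SL_3\rtimes\{1,j\}$, with $jgj^{-1}={}^tg^{-1}$. Let $\sigma$ be a residually absolutely irreducible polarized representation of determinant $1$ over a complete local ring. Write $\sigma^\cc=A\,{}^t\sigma^{-1}A^{-1}$. Then ${}^tA=sA$ with $s^2=s^3=1$, so $A$ is symmetric. Conjugating $\sigma$ by $g$ and rescaling replaces $A$ by $y\,gA\,{}^tg$, so we can arrange $\det A=1$. Thus $\sigma$ extends to $G_{F^+}\to\cG$ by $\cc\mapsto Aj$. The extension is unique up to $\SL_3$-conjugacy: if $y^3(\det g)^2=1$, then $(y\det g)^{-1}g$ has determinant $1$ and has the same effect as $(y,g)$.

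We deform the extension of $\rhobar$, noting that $H^0(G_{F^+},\mathfrak{sl}_3)=0$. We frame at the set $T$ of places that are infinite or lie in $S$. At a real place, the lifts are the symmetric matrices of determinant $1$. These form a smooth scheme of relative dimension $5$, even for $p=2$. So the completed tensor product of the local rings at $T$ has relative dimension $8|T|$.

A Taylor--Wiles set of level $N$ is a set $Q$ of split places outside $S$ such that $q_v\equiv1\pmod{p^{N+k}}$ and $\rhobar(\mathrm{Frob}_v)$ has distinct eigenvalues. By the Greenberg--Wiles formula, the framed deformation ring with ramification allowed at $Q$ is generated over the local rings by $2|Q|+h_Q$ elements. Here $h_Q$ is the dimension of the space of classes in $H^1(G_{F^+,S},W(1))$ that vanish at $Q$.

Put $H=\rhobar(G_{F(\zeta_{p^\infty})})$. Since $H^0(H,W)=H^1(H,W)=0$, a non-zero class restricts to a non-zero homomorphism on the Galois group of $F(\rhobar,\zeta_{p^\infty})$. Its image spans an $H$-submodule of $W$. By largeness this is not contained in $(\gamma-1)W$ for some $\gamma\in H$ with distinct eigenvalues. By Chebotarev's theorem, the class is non-zero at a Taylor--Wiles place of any given level. Hence for every $N$ there is a set $Q$ with $h_Q=0$, of size $h$ independent of $N$.

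\subsection*{Patching}
Let $G$ be the definite unitary group of the identity matrix of size $3$ over $F/F^+$. We use $\OO$-valued automorphic forms on $G$ with trivial central character. The level is Iwahori at $S$, and $G(\OO_v)$ outside $S\cup Q$.

At $v\in Q$, with uniformizer $\pi_v$, let $U_0(v)$ consist of the $g\in\GL_3(\OO_v)$ with $\pi_v^{i-j}\mid g_{ij}$ for $i>j$. Let $\Delta_v\cong(\Z/p^N)^2$ be the quotient by $p^N$-th powers of the diagonal torus of $\PGL_3$ over the residue field. We take level $\ker(U_0(v)\to\Delta_v)$. We localize at $\rhobar$, and at the eigenvalues of the operators $\mathrm{diag}(\pi_v,1,1)$ and $\mathrm{diag}(\pi_v,\pi_v,1)$ given by an ordering of the Frobenius eigenvalues. Every lift at $v$ is a sum of three characters. So the forms that occur are principal series at $v$, and the localization selects one line in the Jacquet module, on which $\Delta_v$ acts through these characters.

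Call the resulting module $M_Q^1$. Define $M_Q^\chi$ in the same way, letting the Iwahori subgroups at $S'$ act through $\chi=(1,\psi,\psi^{-1})$ with $\psi$ of order $p^2$. The stabilizers in the double coset space are finite subgroups of $\PGL_3(F)$. By the choice of $k$, they map trivially to $\Delta_Q=\prod\Delta_v$ and are killed by $\chi$. Hence both modules are free over $\OO[\Delta_Q]$, and they agree modulo $\varpi$.

We patch both systems simultaneously, as in \cite{Taylor}. This gives modules $M^1$ and $M^\chi$ over rings $R_\infty^1$ and $R_\infty^\chi$. These are power series rings in $2h$ variables over the respective products of local rings. The modules are finite free over a power series ring $S_\infty$ in $8|T|+2h$ variables, and $M^1/\varpi\cong M^\chi/\varpi$. If $\mathfrak a\subset S_\infty$ is the augmentation ideal, then $(M^1/\mathfrak a)[1/p]\cong M^1_\emptyset[1/p]$. The three rings have the same dimension, so the modules are maximal Cohen--Macaulay and their supports are unions of components.

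Write a component of $\Spec R_\infty^1$ as $C\times D$, where $D=\prod_{v\in S'}D_v$ and $C$ comprises the other factors. Put $e(C,D)=1$ if it lies in the support of $M^1$, and $e(C,D)=0$ otherwise. A component in the support surjects onto $\Spec S_\infty$, so it contains an automorphic point. There $R_\infty^1$ is regular by temperedness, so $M^1$ is locally free.

The corresponding representation $\pi$ of $G$ has multiplicity one \cite[Chapter 14]{Rog}. So the fibre of $M^1$ at this point is $\bigotimes_{v\in S}\pi_v^{\rm Iw}$. A generic Iwahori-spherical representation with monodromy of type $\nu$ has $m(\nu)$ independent Iwahori-fixed vectors. Therefore the generic rank of $M^1$ on $C\times D$ is
\begin{equation}\label{eqn:rank}
e(C,D)\,m(C)\,m(D),
\end{equation}
where $m(C)$ and $m(D)$ are the products of the numbers $m(\nu)$ over $S_p$ and $S'$.

\subsection*{Level raising}

\begin{lemma}\label{lem:pair}
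There is a perfect $S_\infty[1/p]$-valued pairing on $M^1[1/p]$ for which $R_\infty^1$ is self-adjoint. For $v\in S$, adjunction acts on the Iwahori--Hecke algebra by $g\mapsto w_0\,{}^tg\,w_0$, where $w_0$ is the longest Weyl element.
\end{lemma}
\begin{proof}
Entrywise conjugation is an automorphism $\theta$ of $G$, given at split places by $g\mapsto{}^tg^{-1}$. Define an adelic element $x$ by $x_v=w_0$ for $v\in S$, $x_v=\mathrm{diag}(1,\pi_v,\pi_v^2)$ for $v\in Q$, and $x_v=1$ otherwise. Put
\[
(f_1,f_2)=\sum_y\frac{f_1(y)\,f_2(\theta(y)x^{-1})}{\#\mathrm{Stab}(y)},
\]
summed over the double coset space. The adjoint of $g$ is $x\theta(g)^{-1}x^{-1}$. This anti-automorphism preserves the level. It fixes the spherical double cosets at split places, and the diagonal torus at $Q$. So the operators used to localize are self-adjoint, as is $\Delta_Q$. Hence $\sum_{\delta\in\Delta_Q}(\delta f_1,f_2)\delta^{-1}$ is an $\OO[\Delta_Q]$-bilinear pairing on $M_Q^1$. It is integral and perfect up to a power of $p$ independent of $Q$, since the stabilizers have bounded order. We patch these pairings along with the modules.
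\end{proof}

\begin{lemma}\label{lem:raise}
Suppose that $D$ and $D'$ differ at just one place $v$, where $(D_v,D'_v)$ is as in Lemma~\ref{lem:local}(iii). If $e(C,D)=1$, then $e(C,D')=1$.
\end{lemma}
\begin{proof}
Suppose that $e(C,D')=0$. Take the point of Lemma~\ref{lem:local}(iii) at $v$, and regular points of the other factors. Let $\eta$ be the generic point of the divisor $z=q$ in $C\times D$ through the resulting point. Only $C\times D$ and $C\times D'$ pass through $\eta$. Let $A$ be the image of $R_\infty^1$ in $\mathrm{End}(M^1)$. Then $A_\eta$ is a discrete valuation ring with uniformizer $z-q$, after an unramified extension over which the eigenvalues of $\Phi$ are defined. The module $\Hom_{S_\infty}(A,S_\infty)_\eta$ is free of rank one. So Lemma~\ref{lem:pair} gives a perfect $A_\eta$-valued pairing on the free module $M^1_\eta$.

At each place of $S$ other than $v$, apply the sign idempotent of the finite Hecke algebra. It is self-adjoint, and it has rank one on every generic Iwahori-spherical representation. We obtain a free $A_\eta$-module $P$ of rank $m(D_v)$, with a perfect pairing and an action of the Iwahori--Hecke algebra at $v$. The centre acts through the characteristic polynomial of $\Phi$.

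Let $T_1,T_2$ be the finite simple reflections in the Hecke algebra. Conjugation by $T_{w_0}^{\pm1}$ interchanges them. For one choice of sign it also carries $T_t$ to $T_{w_0tw_0}$ for every dominant $t$. After twisting the pairing by this element, $T_1$, $T_2$ and Bernstein's commutative subalgebra are all self-adjoint.

The generic fibre of $P$ has one of two shapes. It is an irreducible principal series of dimension $6$, or it has dimension $3$ and is induced from a character of the Hecke algebra of $\GL_2\times\GL_1$. Its weights are orderings of the eigenvalues of $\Phi$, and each occurs once. They stay distinct modulo $\eta$. So $P$ is an orthogonal sum of weight lines, each with a perfect pairing.

In both cases, two of the weights differ by a simple reflection that swaps the two eigenvalues with ratio $z$. By Bernstein's relation, the corresponding $T_i$ acts on the sum of these two lines by a matrix
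\[
\begin{pmatrix}(q-1)/(1-z^{-1})&y\\ y'&(q-1)/(1-z)\end{pmatrix}.
\]
The relation $(T_i-q)(T_i+1)=0$ gives
\[
yy'=\frac{(qz-1)(z-q)}{(1-z)^2},
\]
which has valuation $1$. But $T_i$ is self-adjoint, so $y'$ is a unit times $y$, and the valuation is even. This is a contradiction.
\end{proof}

\subsection*{Conclusion}
Let $D_0=\prod_{v\in S'}X_{111}$. Lemma~\ref{lem:raise} gives $e(C,D)\ge e(C,D_0)$ for all $C$ and $D$. Let $n(C)$ be the generic rank of $M^\chi$ on $C\times\prod\Spec R_v^\chi$. Compare the cycles of $M^1/\varpi$ and $M^\chi/\varpi$, using \eqref{eqn:rank} and Lemma~\ref{lem:local}(ii). For each tuple $\nu=(\nu_v)$ of Jordan types we find
\[
\sum_C\sum_{D\text{ of type }\nu}e(C,D)\,m(C)\,\overline C\times\overline D
=\sum_C\sum_{D\text{ of type }\nu}n(C)\,\overline C\times\overline D.
\]
The type of $D_0$ gives $\sum n(C)\overline C=\sum e(C,D_0)m(C)\overline C$. Substituting back, and summing over $\nu$,
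\[
\sum_{C,D}\bigl(e(C,D)-e(C,D_0)\bigr)\,m(C)\,\overline C\times\overline D=0.
\]
Every term is effective, so $e(C,D)$ does not depend on $D$.

The points $\rho$ and $\rho'$ lie on components with the same $C$. The point $\rho'$ is regular and lies in the support of $M^1$. Hence $\rho$ lies in the support of $M^1/\mathfrak a$, and is automorphic. \qed

\section{Hypergeometric Sheaves}

Let $Y=\PP^1\setminus\{0,1,\infty\}$, with coordinate $t$. Let $\beta=(\beta_1,\beta_2,\beta_3)$ be a triple of non-integral rationals with denominator $N$. Write $\cL_\alpha$ for the Kummer sheaf of $(1-t)^{-\alpha}$, and let $f:Y^3\to\mathbb G_m$ be the product map. For a prime $r$, define the $r$-adic sheaf
\[
\cV_\beta=R^2f_!(\cL_{\beta_1}\boxtimes\cL_{\beta_2}\boxtimes\cL_{\beta_3})(1)
\]
over $\Z[\zeta_N,1/Nr]$. We recall some facts from \cite[Chapter 8]{Katz} and \cite{BH}.

On $Y$ this sheaf is lisse of rank $3$, pure of weight $0$, geometrically irreducible and tame. It is the local system of ${}_3F_2(\beta;1,1;t)$. Its monodromy is regular unipotent at $0$ and a pseudo-reflection at $1$. At $\infty$ it is regular, with eigenvalues $\exp(2\pi i\beta_j)$. The monodromy at $0$ and $\infty$ is given by companion matrices. So if none of these eigenvalues reduces to $1$, the reduction modulo $r$ is geometrically irreducible and has regular monodromy at $0$ and $\infty$. By construction, this reduction is unchanged if we add to $\beta$ a triple with $r$-power denominators.

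\begin{lemma}\label{lem:norm}
Galois acts by $\epsilon$ on the inertia invariants of $\cV_\beta$ at $0$. Moreover $\det\cV_\beta\cong\cL_{\beta_1+\beta_2+\beta_3}$, and $\cV_\beta^\cc\cong\cV_{-\beta}\cong\cV_\beta^\vee$.
\end{lemma}
\begin{proof}
The invariants embed in $H^1_c(\mathbb G_m,\cV_\beta)=\bigotimes_jH^1_c(Y,\cL_{\beta_j})(1)$. Each factor is a line with trivial action, because a non-trivial character $\psi$ of a finite field has $\sum_{x\ne0,1}\psi(1-x)=-1$. Thus the monodromy filtration at $0$ has graded pieces $\epsilon,1,\epsilon^{-1}$. The stated isomorphisms hold geometrically, and comparing at $0$ removes the constant twist.
\end{proof}

\begin{lemma}\label{lem:stein}
Let $L\ni\zeta_N$ be a local field of characteristic zero and residue characteristic different from $r$. For $t\in L$ close enough to $0$, the fibre $\cV_{\beta,t}$ is Steinberg.
\end{lemma}
\begin{proof}
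Pass to a finite cover that trivializes the sheaf modulo $r$. After extending $L$, choose a rational point above $0$, and a regular model on which it meets no other cusp. The completed local ring at its reduction is $\OO_L[[y]]$. The sheaf has pro-$r$ monodromy, so it is tame along $y=0$ and the special fibre. By Abhyankar's lemma, inertia at a nearby point acts through $\gamma^m\delta^{m'}$. Here $\gamma$ is regular unipotent, $\delta$ commutes with $\gamma$, and $m/m'$ is the valuation of $y$. This element is a scalar times a regular unipotent for all but at most one value of $m/m'$.
\end{proof}

\begin{lemma}\label{lem:compat}
Let $F\ni\zeta_N$ be a CM field and $t\in Y(F^+)$. Suppose that there is a finite place at which $\cV_{\beta,t}$ is Steinberg, for some $r$ prime to that place. Then for every $r$ the representation $\cV_{\beta,t}$ is polarized, has Hodge--Tate weights $-1,0,1$, and is irreducible over every finite extension. At each finite place its Weil--Deligne representation is tempered and independent of $r$.
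\end{lemma}
\begin{proof}
The fibres are eigenspaces in the cohomology of a cyclic cover of a surface, so they form a weakly compatible system; see \cite[\S2]{PT}. For each embedding of the coefficients, $\cV_\beta(-1)$ is a polarized variation of Hodge structure with types among $(2,0),(1,1),(0,2)$. It has a regular unipotent local monodromy, so by Schmid's theorem each type occurs once. The polarization comes from Lemma~\ref{lem:norm}, and is odd since the rank is odd.

Take $r$ as in the hypothesis. The determinant of a subrepresentation is an algebraic Hecke character of weight $0$, by purity. At the Steinberg place, a proper non-zero subrepresentation has determinant of non-zero weight. So this member is irreducible. By \cite[Theorem A]{PT}, over a finite Galois CM extension the system is a sum of automorphic systems. The same argument applies over that extension, so there is a single summand. Automorphy descends to the fixed field of any decomposition group, as these groups are solvable. Local-global compatibility now gives the last assertion. In particular every member is Steinberg at the given place, and so is irreducible over every finite extension.
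\end{proof}

The \textbf{Frey sheaf} is $\cF=\cV_{(1/3,1/3,1/3)}$. It has determinant $1$ and is lisse in characteristic $2$ when $r\ne2$. Its monodromy is a transvection at $1$, and a cube root of unity times a regular unipotent at $\infty$.

We need four auxiliary sheaves. Put $s=-4t/(1-t)^2$ and $\delta=\frac1{13}(1,3,9)$. Let $\cF_j=s^*\cV_{\beta^{(j)}}$, where
\[
\beta^{(0)}=(\tfrac16,\tfrac23,\tfrac23),\qquad
\beta^{(1)}=\beta^{(0)}+\delta,\qquad
\beta^{(2)}=\beta^{(3)}+\delta,\qquad
\beta^{(3)}=(\tfrac12,\tfrac13,\tfrac23).
\]
Each triple has sum $\frac12$ modulo $\Z$, and $1-s$ is a square. So each $\cF_j$ has determinant $1$. Over $\Q(\zeta_{39})$ there are congruences
\begin{equation}\label{eqn:chain}
\cF_3\equiv\cF_2\pmod{13},\qquad\cF_2\equiv\cF_1\pmod3,\qquad\cF_1\equiv\cF_0\pmod{13}.
\end{equation}
Let $A_t$ be the elliptic curve $y^2+3xy+zy=x^3$, where $z=t/(t-1)$.

\begin{lemma}\label{lem:ends}
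We have $\cF\cong\cF_0\otimes\cL_{1/3}$ and $\cF_3\cong\Sym^2H^1(A_t)(1)$.
\end{lemma}
\begin{proof}
The classical identities of Whipple and of Clausen and Gauss give
\begin{align*}
{}_3F_2(\tfrac13,\tfrac13,\tfrac13;1,1;t)&=(1-t)^{-1/3}\,{}_3F_2(\tfrac16,\tfrac23,\tfrac23;1,1;s),\\
{}_3F_2(\tfrac12,\tfrac13,\tfrac23;1,1;s)&={}_2F_1(\tfrac13,\tfrac23;1;z)^2.
\end{align*}
Here $s=4z(1-z)$, and the ${}_2F_1$ is a period of $A_t$. This gives the isomorphisms geometrically. On all four sheaves Galois acts by $\epsilon$ on the invariants at $t=0$, so there is no constant twist.
\end{proof}

\section{Residual Monodromy and Ramification at $3$}

Let $E$ be the curve $y^2=x^3-x$. The function $x^2$ identifies $E/\mu_4$ with $\PP^1$. Multiplication by $3$ induces the map
\[
\varphi(t)=t\left(\frac{t^2+6t-3}{3t^2-6t-1}\right)^4.
\]

\begin{lemma}\label{lem:mod2}
The projective geometric monodromy group of $\cF$ modulo $2$ is $\Gamma=(\Z[i]/3)\rtimes\mu_4$. It corresponds to the cover $E\to\PP^1$, $P\mapsto x(3P)^2$. Let $\mathsf H\subset\SL_3(\Fbar_2)$ be the preimage of $\Z[i]/3$.
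\begin{enumerate}[(i)]
\item Every finite subgroup of $\SL_3(\Fbar_2)$ that contains $\mathsf H$ as a normal subgroup is large.
\item Let $u\in Y(K)$. If a wild inertia group above $3$ is transitive on $\varphi^{-1}(u)$, then its image in the reduction of $\cF_u$ modulo $2$ is $\mathsf H$.
\end{enumerate}
\end{lemma}
\begin{proof}
The local monodromies have projective orders $4,2,4$. So the projective representation factors through the triangle group $\Z[i]\rtimes\mu_4$ of $E\to E/\mu_4$.

Suppose that the preimage of $\Z[i]$ acts reducibly. By Clifford theory it acts by characters, and the number of distinct characters divides both $3$ and $4$. Then it acts by scalars, and the projective image is cyclic, which is impossible. So it acts irreducibly. Its commutators are scalars of determinant $1$, so cubes act as scalars. This identifies $\Gamma$, and shows that $\mathsf H$ is the Heisenberg group of order $27$.

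As an $\mathsf H$-module, $W$ is the sum of eight distinct non-trivial characters. Each is spanned by a non-central element of $\mathsf H$, which has distinct eigenvalues. Since $\#\mathsf H$ is odd, inflation-restriction gives (i).

The centralizer of $\Gamma$ in $\PGL_3$ is trivial. So the arithmetic monodromy group embeds in $\mathrm{Aut}(\Gamma)$, whose unique Sylow $3$-subgroup is $\Z[i]/3$. Its action on the nine Sylow $2$-subgroups of $\Gamma$ defines a cover of $Y$ that is geometrically $\varphi$. Since $\varphi$ has no automorphisms, this cover is $\varphi$ over $\Q(\zeta_3)$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:three}
Let $\fq\mid3$ be a prime of $K$ whose ramification index $e$ is divisible by neither $4$ nor $9$. Suppose that $u$ and $1-u$ are units at $\fq$. Then wild inertia at $\fq$ is transitive on at least one of $\varphi^{-1}(u)$ and $\varphi^{-1}(1-u)$.
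\end{lemma}
\begin{proof}
Let $L$ be the maximal unramified extension of $K_\fq$. There is a point $P\in E(L)$ with $x(P)^2=u$, and $\varphi^{-1}(u)$ is identified with the $E[3]$-torsor $[3]^{-1}(P)$. As $E$ is supersingular at $3$, inertia acts on $E[3]$ through a cyclic group of order $8/\gcd(8,e)\ge4$. This action is irreducible.

Wild inertia acts on the torsor by a subgroup of translations that is stable under inertia. So it acts either transitively or trivially. In the second case inertia acts through a group of order prime to $3$, and has a fixed point. The same holds for $1-u$.

If the lemma fails, then $u=\varphi(w)$ and $1-u=\varphi(1-w')$ with $w,w'\in L$. Direct expansion gives
\[
\varphi(t)\equiv t^9\pmod3,\qquad\varphi(t)+\varphi(1-t)\equiv1-3t^5(1-t)^5\pmod9.
\]
So $w$ and $w'$ are integral, and have the same residue, which is neither $0$ nor $1$. By the second congruence,
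\[
\varphi(w)-\varphi(w')=1-\varphi(1-w')-\varphi(w')
\]
has valuation $e$. By the first, it is congruent to $(w-w')^9$ modulo $3\fq$. Hence $9\mid e$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:odd}
For each congruence in \eqref{eqn:chain}, the residual geometric monodromy group contains a perfect subgroup $\Lambda$ such that every finite subgroup of $\SL_3$ containing $\Lambda$ is large.
\end{lemma}
\begin{proof}
The reductions are irreducible. Pulling back by $s$ passes to a subgroup of index at most $2$, so we may work with $\cV_{\beta^{(j)}}$. We use Mitchell's classification \cite{Mitchell}. For odd $r$, a finite irreducible subgroup of $\PGL_3(\Fbar_r)$ of order divisible by $13$ is imprimitive, or has a normal subgroup $\Omega_3(q)$, $\PSL_3(q)$ or $\mathrm{PSU}_3(q)$, with $q$ a power of $r$.

For $r=13$, the group contains a unipotent element of order $13$, so it is primitive. It therefore contains a conjugate $\Lambda$ of $\Sym^2\SL_2(\F_{13})$. The $\Lambda$-module $W$ is $\Sym^2\oplus\Sym^4$, and each summand has a vector fixed by the diagonal torus. Finally, $H^1(H,W)=0$ for every irreducible $H$ in dimension $3$ when $r\ge11$, by the appendix to \cite{Thorne12}.

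For $r=3$, the projective group lies in $\PGL_3=\SL_3$. It is generated by elements $g_0,g_1,g_\infty$ with product $1$. Here $g_0$ has order $3$, $g_1$ has order $2$, and $g_\infty$ has eigenvalues $\zeta,-\zeta^3,-\zeta^9$ with $\zeta$ of order $13$. As $1$ is not an eigenvalue, the group is not orthogonal.

Suppose it permutes three lines. Then $g_\infty$ fixes each line, because it has order $26$ and no two opposite eigenvalues. So $g_0$ and $g_1$ induce inverse permutations, which must be trivial. This contradicts irreducibility. Hence the group contains $\Lambda=\SL_3(q)$ or $\SU_3(q)$.

As $\Lambda$ is perfect, $W^\Lambda=0$. So the socle of $W$ is the irreducible module $\mathfrak{sl}_3/\text{scalars}$, in which a regular semisimple element fixes a non-zero vector. By \cite{GHT}, an irreducible $H$ in dimension $3$ and characteristic $3$ has $H^1(H,W)=0$, unless it has an abelian normal subgroup of index $3$ or projective image $\PSL_2(9)$. Neither exception contains $\Lambda$.
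\end{proof}

\section{Automorphy of the Frey Representation}

\begin{lemma}\label{lem:approx}
Let $X$ be an elliptic curve over a totally real field $K$, and let $S$ be a finite set of finite places. For $v\in S$, let $\Omega_v\subset X(K_v)$ be an open subgroup and let $a_v\in X(K_v)$. Let $m\in\{2,3\}$. Suppose that some $y\in X(K)$ satisfies $y\equiv ma_v\pmod{\Omega_v}$ for all $v\in S$.

Then there are a totally real extension $K'/K$ of degree $m$, split at $S$, and a point $x\in X(K')$ lying in $a_v+\Omega_v$ at every place above each $v\in S$. Given a finite quotient of the fundamental group of an open subset of $X$, we can also arrange that $G_{K'}$ surjects onto it through $x$.
\end{lemma}
\begin{proof}
The effective divisors of degree $m$ with sum $y$ form a space $\PP^{m-1}$. At $v\in S$, those consisting of distinct points of $a_v+\Omega_v$ form a non-empty open set: choose $m-1$ of the points generally. Likewise, at each real place those consisting of distinct real points form a non-empty open set.

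The variety of pairs $(x,D)$ with $x\in D$ is a $\PP^{m-2}$-bundle over $X$. So a connected cover of an open subset of $X$ pulls back to an irreducible cover of it. Now apply Hilbert irreducibility with weak approximation on $\PP^{m-1}$.
\end{proof}

\begin{theorem}\label{thm:auto}
Let $K$ be totally real, and let $u\in Y(K)$. Suppose that
\begin{enumerate}[(a)]
\item $\ord_\fP u<0$ for some $\fP\mid2$;
\item $\ord_v(1-u)\ne\ord_v2$ for every $v\mid2$;
\item some wild inertia group above $3$ is transitive on $\varphi^{-1}(u)$.
\end{enumerate}
Then $\cF_u$ is automorphic over $K(\zeta_3)$.
\end{theorem}
\begin{proof}
By (a) and Abhyankar's lemma, $\cF_u$ is Steinberg above $\fP$. So Lemma~\ref{lem:compat} applies to it. Let $\rhobar_u$ be its reduction modulo $2$. Its image contains $\mathsf H$ as a normal subgroup, by Lemma~\ref{lem:mod2}.

\emph{A curve of genus one.} As in Section~\ref{sec:patch}, the sheaf $\cF$ modulo $2$ extends to a homomorphism $\pi_1(Y_K)\to\cG(\Fbar_2)$. Compose it with $\cG\to\cG/\mu_3$. The geometric kernel of the composite, together with the section given by $u$, generates an open subgroup of $\pi_1(Y_K)$. This defines a geometrically connected cover of $Y$ with a $K$-point above $u$. Let $X$ be its completion, with this point as origin. By Lemma~\ref{lem:mod2}, $X\to\PP^1$ is geometrically the map $P\mapsto x(3P)^2$ on $E$.

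Let $K'$ be totally real, and let $u'\in Y(K')$ lift to $X(K')$. The two representations of $G_{K'}$ in $\cG/\mu_3$ given by $u$ and $u'$ are conjugate. Hence, over $K'(\zeta_3)$,
\begin{equation}\label{eqn:twist}
\rhobar_u\cong\rhobar_{u'}\otimes\eta,\qquad\eta^3=\eta\eta^\cc=1.
\end{equation}

The nine points of $X$ above $t=\infty$ differ by $3$-torsion. So they have a common triple $Q\in X(K)$. Geometrically, $Q$ corresponds to a point of $E$ with $x^2=u$. Doubling on $E$ acts on $t=x^2$ by
\[
t\longmapsto\frac{(t+1)^4}{16\,t\,(t-1)^2}.
\]
Let $v\mid2$. By (b), this map sends $u$ to an element of negative valuation. It lowers every negative valuation by $4\ord_v2$. Therefore $2^nQ\to0$ in $X(K_v)$.

\emph{A second parameter.} Choose a solvable totally real extension $K_1/K$ containing $\Q(\zeta_{39})^+$, such that at each place $v\mid39$ some point $C_v$ above $\infty$ is rational. We also require that $\rhobar_u(G_{K_1(\zeta_3)})\supset\mathsf H$. This is possible because $K(\zeta_{39})/K(\zeta_3)$ is unramified above $3$, and the further extension can be taken linearly disjoint from any given one.

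Put $a_v=C_v$ for $v\mid39$ and $a_v=0$ for $v\mid2$. Fix small open subgroups $\Omega_v$. For large $n$ we have $2^nQ\equiv3\cdot2^na_v\pmod{\Omega_v}$ at all these places. Apply Lemma~\ref{lem:approx} $n$ times with $m=2$, and then once with $m=3$. We obtain a totally real field $K'$, solvable over $K$, and a point $u'\in Y(K')$ that lifts to $X(K')$. Put $F'=K'(\zeta_3)$. We can arrange the following.
\begin{enumerate}[(1)]
\item At every place above $2$, $u'$ is as close to $u$ as we wish.
\item At every place above $39$, $s(u')$ is as close to $0$ as we wish.
\item $\rhobar_u(G_{F'})\supset\mathsf H$.
\item The images of $G_{F'}$ on the residual representations in \eqref{eqn:chain} at $u'$ contain the groups $\Lambda$ of Lemma~\ref{lem:odd}. The image on $A_{u'}[5]$ contains $\SL_2(\F_5)$.
\end{enumerate}
For (4) we use that these groups are perfect, so they survive on the solvable cover $X$. For the same reason each $\Lambda$ survives in the cyclotomic tower. The group $\mathsf H$ survives over $F'(\zeta_{2^\infty})$ because its order is odd.

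\emph{The chain of congruences.} By (4) and \cite[Theorem 3]{FLS}, the curve $A_{u'}$ is modular over $K'$. By Lemma~\ref{lem:ends}, the symmetric square lift and base change, $\cF_{3,u'}$ is automorphic over $F'$.

By (2) and Lemmas~\ref{lem:stein} and~\ref{lem:compat}, every $\cF_{j,u'}$ is Steinberg at all places above $39$. By Lemma~\ref{lem:link}, consecutive members of \eqref{eqn:chain} are linked. Applying Theorem~\ref{thm:lift} at the primes $13$, $3$, $13$ shows that $\cF_{0,u'}$ is automorphic over $F'$. By Lemma~\ref{lem:ends}, so is $\cF_{u'}$.

Finally let $v\mid2$. Choose a finite extension $L$ of the completion of $K_1(\zeta_3)$ over which $\cF_u$ is trivial modulo $2$ and modulo $5$. By (1) and Krasner's lemma, the same holds for $\cF_{u'}$. Then inertia acts unipotently on both $5$-adic representations. By Lemma~\ref{lem:compat}, both $2$-adic representations are semistable over $L$.

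The point $\cF_u$ of $R_L^{\rm st}$ is regular, so it lies on exactly one component. By Krasner's lemma again, $\cF_{u'}$ is arbitrarily close to it, and so lies on the same component. Thus $\cF_u$ and $\cF_{u'}\otimes\eta$ are linked, where $\eta$ now denotes the Teichm\"uller lift. By \eqref{eqn:twist}, Lemma~\ref{lem:mod2}(i) and Theorem~\ref{thm:lift} at $2$, the representation $\cF_u$ is automorphic over $F'$. We pass to the Galois closure of $K'/K$, which is solvable and totally real, and descend to $K(\zeta_3)$.
\end{proof}

\section{Level Lowering}

From now on $F=K(\zeta_3)$, and $p$ is a prime that is large in terms of $K$. For $x\in K^\times$, let $\kappa(x)$ be its cubic Kummer character, so that $\kappa(x)\kappa(x)^\cc=1$. We normalize it so that $\cF\otimes\kappa(t)^{-1}$ has unipotent monodromy at $\infty$.

\begin{lemma}\label{lem:pth}
Suppose that $u$ and $1-u$ are non-zero $p$-th powers in $K$, and let $v\nmid3$ be a finite place of $F$. Let $\sigma$ be the reduction modulo $p$ of $\cF_u\otimes\kappa(u)^{-1}$ if $\ord_vu<0$, and of $\cF_u$ otherwise. If $v\nmid p$, then $\sigma$ is unramified at $v$. If $v\mid p$, then $\sigma$ is Fontaine--Laffaille at $v$, with weights $-1,0,1$.
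\end{lemma}
\begin{proof}
If $u$ reduces to a cusp, let $\tau\in\{t,1-t,1/t\}$ be the parameter there. The sheaf in question has unipotent monodromy at this cusp, and $\tau(u)$ is a $p$-th power.

Suppose that $v\nmid p$. If $u$ does not reduce to a cusp, the sheaf is lisse at its reduction. Otherwise, by Abhyankar's lemma, inertia acts through the $\ord_v\tau(u)$-th power of the local monodromy. This is trivial modulo $p$.

Suppose that $v\mid p$. For $t\in Y$, the closure of $x_1x_2x_3=t$ in $(\PP^1)^3$ is smooth, and the divisors $x_i=0,1,\infty$ cut out a normal crossings divisor on it. Resolving the triple cover branched there realizes the sheaf, up to Tate twist, as a summand of $R^2$ of a smooth projective family over $Y$. This family becomes semistable after a base change $\tau=y^m$ at each cusp. These data spread out over $\Z[\zeta_3,1/M]$ for a fixed $M$.

For large $p$, Faltings's comparison theorem \cite[Theorems $2.6'$ and 6.2]{Faltings} associates the mod $p$ sheaf with a logarithmic Fontaine--Laffaille module on the $y$-line. This module descends to the $\tau$-line, because the monodromy is unipotent and $m$ is prime to $p$. If $u$ does not reduce to a cusp, we specialize directly.

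Otherwise pull back along $\tau=\xi^p$, which commutes with the standard Frobenius lifts. The residue of the connection is multiplied by $p$, and so vanishes. The pullback is therefore a Fontaine--Laffaille module without poles on the $\xi$-line. Specializing at $\xi=\tau(u)^{1/p}\in\OO_{F_v}$ gives the result.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\fm$ be an ideal of $K$ prime to $p$. Let $\rho:G_F\to\SL_3(\Qbar_p)$ be automorphic. Suppose that $\rhobar$ is irreducible over $F(\zeta_p)$, unramified outside $3p\fm$, and Fontaine--Laffaille with weights $-1,0,1$ above $p$.

Then $\rhobar$ has an automorphic lift that is crystalline above $p$ and unramified outside $3p\fm$. At the places dividing $3\fm$ it has the same inertial type as $\rho$, ignoring monodromy.
\end{lemma}
\begin{proof}
As $p\ge11$, the image of $G_{F(\zeta_p)}$ is adequate \cite[Appendix]{Thorne12}. Choose a solvable CM extension $F_1/F$, linearly disjoint from $F(\rhobar,\zeta_p)$, with $F_1/F_1^+$ unramified at all finite places. We require that the places dividing $3p\fm$, and those where $\rho$ ramifies, split in $F_1/F_1^+$. We also require that $\rho$ becomes semistable above $p$.

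Consider forms on the definite unitary group over $F_1^+$. The stabilizers have order prime to $p$. An affine generic character of a pro-$p$ Iwahori subgroup has order $p$, so it is trivial modulo $\varpi$. Hence $\rhobar|_{G_{F_1}}$ arises from a form of weight $0$ that contains such a character at every place above $p$. This form is supercuspidal at those places \cite{GR}, so its Galois representation is potentially crystalline.

By \cite[Theorem 1.1]{BLL}, for $p\ge5$ every potentially crystalline three-dimensional representation with Hodge--Tate weights $0,1,2$ is potentially diagonalizable. So $\rhobar|_{G_{F_1}}$ is potentially diagonalizably automorphic.

We now use the method of Khare and Wintenberger, in the form given in \cite[\S5]{BG}, which allows places that do not split in $F/K$. Let $R$ be the polarized deformation ring of $\rhobar$ over $F$, unramified outside $3p\fm$. At places dividing $3\fm$ we impose a component containing $\rho$. Above $p$ we impose the Fontaine--Laffaille condition, which is formally smooth of the expected dimension at both split and inert places \cite[Proposition 3.2.7]{LTXZZ}. Then $\dim R\ge1$ by \cite[\S5.1]{BG}.

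Over $F_1$, these local conditions restrict into components that are potentially diagonalizable above $p$. By \cite[Theorem 4.4.1]{BLGGT} there is an automorphic lift on those components. By \cite[Theorem 2.3.2]{BLGGT} the corresponding deformation ring is finite over $\OO$. The ring $R$ is finite over it \cite[Lemma 1.2.3]{BLGGT}. Therefore $R$ has a $\Qbar_p$-point. This point is automorphic over $F_1$ by \cite[Theorem 4.2.1]{BLGGT}, and hence over $F$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:degreeone}}

Fix prime ideals $\fm\nmid6$ representing the ideal classes of $K$. Scale a solution $(a,b,c)$ so that it is integral and generates one of these ideals $\fm$. Throughout, $p$ is large in terms of $K$.

By \cite[\S\S2--4]{FS}, the mod $p$ representation of the Frey curve $y^2=x(x-a^p)(x+b^p)$ arises from a Hilbert newform $\mathfrak f$. This form has parallel weight $2$ and level supported on $2\fm$, and it belongs to a finite set depending only on $K$.

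Suppose that a prime $\fq\mid3$ divides $abc$. Then the Frey curve is multiplicative at $\fq$, so $a_\fq(\mathfrak f)\equiv\pm(\Norm\fq+1)$ modulo a prime above $p$. Equality is impossible for a cusp form, so this bounds $p$. Hence $abc$ is prime to $3$.

Suppose now that (i) fails at $\fP$. After permuting, $\ord_\fP c>\ord_\fP a=\ord_\fP b$. Put
\[
u=(-a/c)^p,\qquad1-u=(-b/c)^p.
\]
Both have negative valuation at $\fP$, and both are units above $3$. By (T) and Lemma~\ref{lem:three}, after possibly swapping $a$ and $b$, some wild inertia group $I$ above $3$ is transitive on $\varphi^{-1}(u)$. For $v\mid2$ we have $\ord_v(1-u)\in p\Z$, so $\ord_v(1-u)\ne\ord_v2$. By Theorem~\ref{thm:auto}, the $p$-adic representation
\[
\rho=\cF_u\otimes\kappa(c^p)
\]
is automorphic over $F$.

By Lemma~\ref{lem:mod2}, $I$ acts irreducibly on the $2$-adic member of the system. By Lemma~\ref{lem:compat} it acts irreducibly on $\rho$. It acts through a finite $3$-group, so it is irreducible on $\rhobar$ too. As $I\subset G_{F(\zeta_p)}$, the representation $\rhobar$ is irreducible over $F(\zeta_p)$.

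Let $v\nmid3\fm$. If $v\nmid c$, then $\kappa(c^p)$ is unramified at $v$. If $v\mid c$, then $\kappa(c^p)\kappa(u)=\kappa(a^p)$ is unramified at $v$. So by Lemma~\ref{lem:pth}, $\rhobar$ satisfies the hypotheses of Lemma~\ref{lem:lower}. Let $\pi$ be the cuspidal representation that the lemma provides.

The conductor of $\pi$ is supported on $3\fm$. At these places the inertial type is a three-dimensional representation of a finite group, with character valued in $\Q(\zeta_3)$. By Schur's bound, the order of that group is bounded. A local field has only finitely many extensions of bounded degree, so the conductor of $\pi$ is bounded in terms of $K$. As $\pi$ has weight $0$, it belongs to a finite set that is independent of $p$ and of the solution.

Let $w$ be a place of $F$ above $\fP$, with norm $q$. The representation $\pi_w$ is unramified and tempered. So its Frobenius eigenvalues $\alpha_1,\alpha_2,\alpha_3$ satisfy
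\[
\prod_{i\ne j}(\alpha_i-q\alpha_j)\ne0.
\]
On the other hand, $\rho$ is Steinberg at $w$. So two eigenvalues of $\rhobar(\mathrm{Frob}_w)$ have ratio $q$. Thus a prime above $p$ divides one of finitely many non-zero algebraic numbers. This bounds $p$ and proves (i).

For (ii), let $[K:\Q]$ be odd and let $2$ be inert. We use the analysis of the Frey curve in \cite[\S4]{FS}; see also \cite[Corollary 2.4]{FK}. For large $p$, the form $\mathfrak f$ corresponds to an elliptic curve over $K$ with full $2$-torsion and potentially good reduction away from $2$. By (i), the Frey curve has potentially good reduction at $2$, with inertia image of order divisible by $3$. It follows that the invariant $j'$ of the new curve satisfies $\ord_2j'\ge0$ and $3\nmid\ord_2j'$.

Write
\[
j'=\frac{2^8(1-\lambda+\lambda^2)^3}{\lambda^2(1-\lambda)^2},\qquad\lambda\in K.
\]
Among the six choices of $\lambda$, take one with $\ord_2\lambda=0$, and put $n=\ord_2(1-\lambda)\ge0$. Since $j'$ is integral, $\lambda$ and $\mu=(1-\lambda)/2^n$ are units. If $n>0$, then $\ord_2j'=8-2n$, so $n=2$ or $3$. This proves Theorem~\ref{thm:main}.

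For Theorem~\ref{thm:degreeone}, let $\fP\mid2$ have residue field $\F_2$. By (i), $a/c$ and $b/c$ are units at $\fP$. Reducing \eqref{eqn:fermat} gives $1+1+1=0$ in $\F_2$, which is false. \qed

\section{Proof of Theorem~\ref{thm:cyclic} and the Corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
Let $K$ be cyclic of degree $\ell\ge5$. It is totally real, and each ramified prime is $\ell$ or is congruent to $1$ modulo $\ell$. So $2$ and $3$ are unramified, and (T) holds. Suppose that asymptotic Fermat fails over $K$. By Theorem~\ref{thm:degreeone}, $2$ is inert. By Theorem~\ref{thm:main}, equation \eqref{eqn:unit} has a solution.

We now follow \cite{FKS}. A ramified prime $q$ is totally ramified. Modulo the prime above $q$, a unit is congruent to a rational integer, and the $\ell$-th power of that integer is congruent to the norm $\pm1$. Applying this to $\lambda$ and $\mu$ shows that $q$ divides
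\[
R_{\ell,n}=\Res\bigl(X^{2\ell}-1,\ (X-1)^{2\ell}-2^{2n\ell}\bigr).
\]
A common complex root would satisfy $|X|=1$ and $|X-1|=2^n$. This is impossible for $n\ge2$. For $n=0$ it forces $X$ to have order $6$, which does not divide $2\ell$. So $K$ is unramified outside the non-zero integer $R_{\ell,0}R_{\ell,2}R_{\ell,3}$. Only finitely many fields of degree $\ell$ have this property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quad}]
The prime $2$ splits or ramifies, and (T) holds. Apply Theorem~\ref{thm:degreeone}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
Let $K$ be a totally real cubic field over which asymptotic Fermat fails. It satisfies (T). By Theorem~\ref{thm:degreeone}, $2$ is inert, so \eqref{eqn:unit} has a solution. We sieve by ramified primes, as Khawaja and Siksek \cite{KS} do for the unit equation.

Let $\delta$ and $\delta'$ be the norms of $\lambda$ and $\mu$. If $q$ ramifies in $K$, the characteristic polynomial of $\lambda$ has roots $x,x,x'$ in $\F_q$. They satisfy $x^2x'=\delta$ and $(1-x)^2(1-x')=8^n\delta'$. So $x$ is a root modulo $q$ of
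\[
g(X)=(X-1)^2(X^2-\delta)-8^n\delta'X^2.
\]
The only possible rational roots of $g$ are $\pm1$. We have $g(1)\ne0$, and $g(-1)\ne0$ because $n\ne1$. Thus $g$ is irreducible or is a product of two irreducible quadratics. In either case Chebotarev's theorem gives a set of primes of positive density modulo which $g$ has no root. None of these primes ramifies in $K$.

By Davenport and Heilbronn \cite{DH}, the proportion of totally real cubic fields unramified at a finite set of primes is $\prod q^2/(q^2+q+1)$. This tends to $0$ as the finite set exhausts a set of positive density. There are only twelve polynomials $g$, so the fields in question have density zero.
\end{proof}

\end{document}
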